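\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hypertexnames=false]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{question}[prop]{Question}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Mst}{\overline{\mathcal{M}}}
\newcommand{\Mco}{\overline{M}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\renewcommand{\bar}{\overline}
\renewcommand{\tilde}{\widetilde}

\begin{document}
\title[Purity for families of surfaces of general type]{Purity for families of\\ surfaces of general type}
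\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth projective family of minimal surfaces of general type,
defined outside a closed subset of codimension at least $2$ in a regular scheme
of characteristic $0$, extends uniquely to such a family over the whole scheme.
This is the analogue for surfaces of Moret-Bailly's purity theorem for curves.
For smooth families of complex varieties of general type of any dimension, we
show that the canonical models extend to a stable family with klt fibers.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A purity theorem asserts that objects of some kind, varying over a regular
base, can only degenerate along divisors.
The model is the theorem of Zariski and Nagata \cite[Exp.\ X, \S 3]{sga1} on
finite \'etale covers, which are the smooth proper families of relative
dimension $0$.
In higher relative dimension one needs a class of varieties with separated
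moduli, and the first class to consider is that of varieties with ample
canonical bundle.
Call an open subset of a scheme \emph{large} if its complement has codimension
at least $2$.

\begin{question}
\label{question}
Let $S$ be a regular noetherian scheme, $U\subset S$ a large open subset, and
$f\colon X\to U$ a smooth projective family of $n$-dimensional varieties with
ample canonical bundle. Does $f$ extend to such a family over $S$?
\end{question}

For $n=1$ the answer is yes, by a theorem of Moret-Bailly \cite{mb}. This was
extended to stable curves by de Jong and Oort \cite{djo} and to log regular
bases by Mochizuki \cite{mochizuki}.
The corresponding statement for abelian schemes in characteristic $0$ is due
to Grothendieck \cite{grothendieck}.

To our knowledge, Question \ref{question} has been open for $n=2$, even when
$S=\A^2_\C$.
Dolgachev \cite{dolgachev} and K\"allstr\"om \cite{kallstrom} bound the
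codimension of the non-smooth locus of a morphism that is already given over
all of $S$, under hypotheses on its singularities.
The purity lemma of Abramovich and Vistoli \cite[Lem.\ 2.4.1]{av} extends a map
to a separated moduli stack, provided that the map to the coarse space is known
to extend.
The Picard theorems of Deng, Lu, Sun, and Zuo \cite{dlsz} give meromorphic
extensions of holomorphic moduli maps, which may have points of indeterminacy.
We answer the question for surfaces in characteristic $0$, and we allow the
canonical bundle to be nef and big.

\begin{thm}
\label{main-theorem}
Let $S$ be a regular noetherian $\Q$-scheme and $U\subset S$ a large open
subset. Every smooth projective family of minimal surfaces of general type over
$U$ extends to such a family over $S$, uniquely up to unique isomorphism.
If the fibers over $U$ have ample canonical bundle, then so do all the fibers.
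\end{thm}

One consequence is that the discriminant of a fibration in surfaces of general
type is a divisor. No hypothesis is needed on the singularities of the
degenerate fibers, and flatness is not assumed.

\begin{cor}
\label{cor:discriminant}
Let $f\colon X\to S$ be a projective surjective morphism of complex varieties,
with $X$ normal, $S$ smooth, and all fibers connected of dimension $2$.
Suppose that $K_X$ is $\Q$-Cartier and $f$-nef, and that the general fiber is
smooth of general type.
Then the set of points of $S$ over which $f$ is not smooth is empty or of pure
codimension $1$.
\end{cor}

For $n\ge 4$, varieties with small dual variety show that the answer to
Question \ref{question} is no (see \S \ref{subsec:fourfolds}).
The following statement holds in every dimension, and is the main step toward
Theorem \ref{main-theorem}.

\begin{thm}
\label{thm:klt}
Let $B$ be a smooth complex variety, $U\subset B$ a large open subset, and
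$f\colon X\to U$ a smooth projective family of varieties of general type.
Then the relative canonical model of $f$ extends to a stable family over $B$,
all of whose fibers are normal with klt singularities.
\end{thm}

We do not settle Question \ref{question} for $n=3$, and our method says nothing
in positive or mixed characteristic.

The basic estimate concerns a relative $m$-canonical form $s$ on a smooth family
over a punctured surface: the integrals of $|s|^{2/m}$ over the fibers stay
bounded near the puncture.
To prove it we use the construction of Viehweg and Zuo \cite{vz1,vz2}, which
compares iterated Kodaira--Spencer maps with the Higgs field of the cyclic cover
defined by $s$. We apply the maximum principle to the sum of all the iterates.
The link between such integrals and the singularities of one-parameter
degenerations was studied by Wang \cite{wang} and Takayama \cite{takayama}.

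In Section \ref{sec:stable} we recall what we need about stable families, and
reduce Theorem \ref{main-theorem} to the case of a complex base
(Proposition \ref{prop:first}).
In Section \ref{sec:maps} we reduce Theorem \ref{thm:klt} to a statement about
the coarse moduli map on a punctured surface (Proposition \ref{prop:second}).
The estimate is Proposition \ref{prop:bounded}, proved in
Section \ref{sec:integrals}. Combined with semipositivity, it gives
Theorem \ref{thm:klt} in Section \ref{sec:klt}.
Section \ref{sec:surfaces} contains three lemmas on families of surface
singularities, from which we deduce Theorem \ref{main-theorem} and
Corollary \ref{cor:discriminant} in Section \ref{sec:proof}.

\subsection*{Conventions}
A morphism is projective if it is proper and admits a relatively ample line
bundle. Varieties are irreducible, with the exception of stable varieties.
Smooth families have geometrically connected fibers, and properties of fibers
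refer to geometric fibers. Points of complex varieties are closed points.
For singularities of pairs we follow \cite{km}; smooth points are counted among
the Du Val singularities.

\section{Stable varieties and minimal surfaces}
\label{sec:stable}

\subsection{Stable families}
\label{subsec:stable}
Here we work over $\C$.
A \emph{stable variety} is a connected projective semi-log-canonical variety
with ample canonical divisor.
A \emph{stable family} is a flat projective morphism $g\colon W\to T$ whose
fibers are stable varieties, such that every reflexive power
$\omega^{[i]}_{W/T}$ is flat over $T$ and commutes with base change.
When $T$ is reduced, the last condition holds as soon as one positive reflexive
power is invertible \cite[Ch.\ 3]{kollar-families}.
We use the following results.

\begin{itemize}
\item[(S1)] Stable families of fixed dimension and canonical volume form a
proper Deligne--Mumford stack $\Mst$, with projective coarse moduli space
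$\Mco$ \cite{kollar-families}, \cite{fujino}.
\item[(S2)] There is an $m_0>0$ such that, for every positive multiple $m$ of
$m_0$ and every family $g\colon W\to T$ in $\Mst$, the sheaf
$\omega^{[m]}_{W/T}$ is invertible and relatively very ample, and
$g_*\omega^{[m]}_{W/T}$ is locally free and commutes with base change.
If $T$ is a smooth projective curve, then $g_*\omega^{[m]}_{W/T}$ is nef
\cite[Thm.\ 1.7]{fujino}.
\item[(S3)] Let $f\colon X\to U$ be a smooth projective family of varieties of
general type over a smooth variety. The sheaves $f_*\omega_{X/U}^m$ are locally
free and commute with base change \cite{siu}, and their sum is a finitely
generated algebra \cite{bchm}. So its $\Proj$, the relative canonical model
$f^{\can}\colon X^{\can}\to U$, is a stable family whose fibers are the
canonical models of the fibers of $f$. We have
$f^{\can}_*\omega^{[m]}_{X^{\can}/U}=f_*\omega^m_{X/U}$.
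\end{itemize}

In the situation of (S3) we call the induced morphism $U\to \Mco$ the
\emph{coarse moduli map} of $f$.

\subsection{Failure of purity for fourfolds}
\label{subsec:fourfolds}
Let $G\subset \PP^9$ be the Grassmannian of $2$-planes in $\C^5$.
Its dual variety has codimension $3$; see for instance \cite{ein}.
Hence for three general linear forms $\ell_1,\ell_2,\ell_3$, no hyperplane in
their span is tangent to $G$.
It follows that every subspace of this span cuts out a smooth subvariety of $G$
of the expected dimension.

Let $\widehat{G}\subset \PP^{10}$ be the cone over $G$, with additional
coordinate $z$, and set
\[ Q=\{\ell_1=b_1z,\ \ell_2=b_2z,\ \ell_3=b_3z\}\subset \widehat{G}\times \A^3. \]
For $b\ne 0$, projection from the vertex identifies $Q_b$ with the section of
$G$ by the forms $\sum c_i\ell_i$ with $\sum c_ib_i=0$, which is a smooth
fourfold.
The fiber $Q_0$ is the cone over a smooth quintic del Pezzo threefold. It has
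one singular point, which is terminal.
Since $\widehat{G}$ is Gorenstein with dualizing sheaf $\cO(-6)$, the family $Q$
is flat with $\omega_{Q/\A^3}\cong\cO(-3)$.

Let $W\to Q$ be the double cover branched along a general octic hypersurface of
$\PP^{10}$. Then $\omega_{W/\A^3}$ is the pullback of $\cO(1)$.
Over a neighborhood $B$ of the origin, $W$ is a stable family whose only
singular fiber is $W_0$.
By Lemma \ref{lem:lifting} below, it is the only stable family over $B$ with
the given restriction to $B\smallsetminus\{0\}$.
So the answer to Question \ref{question} is no for $n=4$. Taking products with
curves of genus $2$ gives the same conclusion for all $n\ge 4$.

\subsection{Uniqueness}
\label{subsec:uniqueness}
Let $S$ be a regular noetherian $\Q$-scheme, $j\colon U\to S$ the inclusion of a
large open subset, and $f\colon X\to U$ a smooth projective family of minimal
surfaces of general type.
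By an \emph{extension} of $f$ we mean such a family
$\bar f\colon \bar X\to S$ together with an isomorphism $\bar X_U\cong X$ over
$U$.
As $X$ is a large open subset of the regular scheme $\bar X$, every line bundle
$H$ on $X$ extends uniquely to a line bundle $\bar H$ on $\bar X$.

\begin{lemma}
\label{lem:unique}
Let $\bar f$ be an extension of $f$, and let $H$ be an $f$-ample line bundle.
For all sufficiently large $k$, the line bundle
$\bar H\otimes\omega_{\bar X/S}^k$ is $\bar f$-ample and
\begin{equation}
\label{eqn:proj}
\bar X\cong \Proj_S\bigoplus_{i\ge 0} j_*f_*(H\otimes \omega_{X/U}^k)^{i}.
\end{equation}
In particular, an extension is unique up to unique isomorphism, and if
$\omega_{X/U}$ is $f$-ample then $\omega_{\bar X/S}$ is $\bar f$-ample.
\end{lemma}

\begin{proof}
Let $C$ be a $(-2)$-curve in a geometric fiber of $\bar f$, and let $R$ be the
completion of the strict henselization of $S$ at the corresponding point.
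The normal bundle $N$ of $C$ in the fiber has $h^0(N)=0$ and $h^1(N)=1$.
So the complete local ring at $[C]$ of the Hilbert scheme of $\bar X_R$ over $R$
is a quotient of $R$ of dimension at least $\dim R-1$
\cite[Thm.\ I.2.10]{kollar-rational}.
Its spectrum meets the pre-image of $U$. Thus $C$ is a specialization of a
curve in a fiber of $f$, and $\bar H\cdot C>0$.

On each geometric fiber, therefore, $\bar H$ is ample relative to the morphism
to the canonical model, and $\bar H\otimes\omega_{\bar X/S}^k$ is ample for
large $k$. Ampleness on fibers is an open condition, it persists when $k$ is
increased, and $S$ is noetherian. This proves the first assertion.
Formula \eqref{eqn:proj} follows, since sections of line bundles extend uniquely
from $X$ to $\bar X$.
The formula gives an isomorphism between any two extensions, which is unique
because $X$ is dense.
For the last assertion, take $H=\omega_{X/U}$.
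\end{proof}

\subsection{First reduction}

\begin{prop}
\label{prop:first}
Suppose that extensions exist whenever $S$ is a smooth affine complex variety.
Then Theorem \ref{main-theorem} holds.
\end{prop}

\begin{proof}
By Lemma \ref{lem:unique}, only existence is in question, and extensions over
the members of a finite open cover of $S$ glue to an extension over $S$.
We will use that, in a smooth projective family of surfaces, the locus of
minimal fibers of general type is open. Indeed, it is the locus where $K^2>0$,
$H^1(5K)=0$, and $|5K|$ has no base points.

Suppose first that $S$ is smooth of finite type over $\Q$.
By hypothesis there is an extension over $S_\C$. It is defined over a finitely
generated $\Q$-subalgebra of $\C$. By specializing we obtain an extension over
$S_L$ for a finite Galois extension $L/\Q$.
By Lemma \ref{lem:unique} it carries a descent datum, compatible with a
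relatively ample line bundle. So it descends to $S$.

In general, by spreading out, it suffices to treat $S=\Spec(R)$ with $R$
regular local. Let $x_1,\dots,x_r$ generate the ideal of $S\smallsetminus U$.
By Popescu's theorem \cite{popescu}, $R$ is a filtered colimit, along local
homomorphisms, of local rings $R_i$ of smooth $\Q$-schemes.
We lift the $x_l$ compatibly to the $R_i$, and let $U_i\subset\Spec(R_i)$ be the
complement of their common zero locus.
A non-unit of $R_i$ dividing all the $x_l$ would map to a non-unit of $R$
dividing all the $x_l$, which is impossible since $U$ is large.
As $R_i$ is factorial, $U_i$ is large.

We have $U=\varprojlim U_i$, so for some $i$ the family $f$ is the pullback of a
smooth projective family of minimal surfaces of general type over $U_i$.
This spreads out to a large open subset of a smooth $\Q$-scheme of finite type
having $R_i$ as a local ring.
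By the previous case it has an extension over $\Spec(R_i)$, which we pull back
to $S$.
\end{proof}

\section{Maps to the moduli stack}
\label{sec:maps}

From now on we work over $\C$.

\subsection{Lifting from the coarse space}
The next result is a form of the purity lemma of Abramovich and Vistoli
\cite[Lem.\ 2.4.1]{av}. We include the proof, as we need it for bases of any
dimension.

\begin{lemma}
\label{lem:lifting}
Let $U$ be a large open subset of a smooth variety $B$.
A morphism $U\to \Mst$ has at most one extension to $B$, up to unique
isomorphism. It has one if the composite $U\to \Mco$ extends to $B$.
\end{lemma}

\begin{proof}
The scheme of isomorphisms between two extensions is finite over $B$. Since $B$
is normal, a section over $U$ extends uniquely. This proves the first
assertion, and shows that the second is \'etale local on $B$.

\'Etale locally over $\Mco$, the stack $\Mst$ has the form $[\Spec(A)/G]$ with
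$G$ finite \cite[Lem.\ 2.2.3]{av}. So we may assume given a $G$-torsor $P\to U$
and an equivariant morphism $P\to\Spec(A)$.
By Zariski--Nagata purity, $P$ extends to a $G$-torsor $\bar P\to B$.
The morphism to $\Spec(A)$ extends as well, because $P$ and $\bar P$ have the
same regular functions.
\end{proof}

\subsection{Second reduction}

\begin{prop}
\label{prop:second}
Suppose that for every smooth affine surface $B$, point $o\in B$, and smooth
projective family of varieties of general type over $B\smallsetminus\{o\}$, the
coarse moduli map extends to $B$ and sends $o$ to the class of a klt variety.
Then Theorem \ref{thm:klt} holds.
\end{prop}

\begin{proof}
Let $B$, $U$, $f$ be as in Theorem \ref{thm:klt}. Put $Z=B\smallsetminus U$, and
let $\Gamma\subset B\times\Mco$ be the closure of the graph of the coarse moduli
map.
Let $(b,v_1)$ and $(b,v_2)$ be points of $\Gamma$ with $b\in Z$.
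We show that $v_1=v_2$ and that this point is the class of a klt variety.
Then $\Gamma\to B$ is finite and birational, hence an isomorphism, and we
conclude by Lemma \ref{lem:lifting}.

After shrinking $B$ there is an \'etale morphism $\epsilon\colon B\to\A^d$ with
$\epsilon(b)=0$.
By normalizing a curve in $\Gamma$, we find for $i=1,2$ a smooth pointed curve
and a morphism $\gamma_i\colon (C_i,c_i)\to (B,b)$, such that
$\gamma_i^{-1}(Z)=\{c_i\}$ and the coarse moduli map along $C_i$ has limit $v_i$
at $c_i$.
We may suppose that there is a regular function $t_i$ on $C_i$ vanishing exactly
at $c_i$. For $a\in\A^d$ define
\[
\varphi_a\colon C_1\times C_2\to\A^d,\qquad
(p,q)\mapsto \epsilon\gamma_1(p)+\epsilon\gamma_2(q)+t_1(p)t_2(q)\,a.
\]
Let $Z'$ be the closure of $\epsilon(Z)$, so that $\dim Z'\le d-2$.
The triples $(p,q,a)$ with $t_1(p)t_2(q)\ne 0$ and $\varphi_a(p,q)\in Z'$ form a
set of dimension at most $d$.
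We may therefore fix $a$ for which there are only finitely many such pairs
$(p,q)$.

Let $\Sigma$ be the fiber product of $\varphi_a$ and $\epsilon$, and let
$o=(c_1,c_2,b)\in\Sigma$.
The projection $\Sigma\to C_1\times C_2$ is \'etale. It has the sections
\[ p\mapsto (p,c_2,\gamma_1(p)),\qquad q\mapsto (c_1,q,\gamma_2(q)) \]
over the two components of $\{t_1t_2=0\}$, and near $o$ their images make up the
whole pre-image of $\{t_1t_2=0\}$.
Hence $o$ is an isolated point of the pre-image of $Z$ in $\Sigma$.
We apply the hypothesis to the pullback of $f$ to a punctured affine
neighborhood of $o$.
The coarse moduli map extends, and its value at $o$ is the class of a klt
variety. Restricting to the two sections, we see that this value equals both
$v_1$ and $v_2$.
\end{proof}

\section{Fiber integrals of pluricanonical forms}
\label{sec:integrals}

In this section $B$ is a smooth affine surface, $U=B\smallsetminus\{o\}$, and
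$f\colon X\to U$ is a smooth projective family of $n$-dimensional varieties.
We write $\omega=\omega_{X/U}$.
An $m$-canonical form $s$ on a complex manifold determines a measure
$|s|^{2/m}$. So a section $s\in H^0(X,\omega^m)$ determines a continuous function
on $U$,
\[ \nu_s(b)=\int_{X_b}|s|^{2/m}. \]

\begin{prop}
\label{prop:bounded}
For every $m\ge 1$ and $s\in H^0(X,\omega^m)$, the function $\nu_s$ is bounded on
a punctured analytic neighborhood of $o$.
\end{prop}

We may assume that $s\ne 0$, and that there is an \'etale morphism
$(x,y)\colon B\to\A^2$ sending $o$ to the origin.

\subsection{The cyclic cover}
\label{subsec:cover}
We recall the construction of Viehweg and Zuo \cite{vz1,vz2} in the simple form
that we need.
In the total space of $\omega$, choose an irreducible component of the locus of
$m$th roots of $s$, and let $Y$ be a projective resolution of it.
We obtain a surjective, generically finite morphism $\psi\colon Y\to X$ and a
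section $\eta\in H^0(Y,\psi^*\omega)$ with $\eta^m=\psi^*s$.
The morphism $h=f\circ\psi$ is projective, and it is smooth over
$V=B\smallsetminus T$ for some closed curve $T\subset B$ containing $o$.

Fix a K\"ahler form $\lambda$ on the quasi-projective variety $Y$, induced by an
embedding in projective space.
On $V$ we have the Hodge bundle
\[ E=\bigoplus_{q=0}^n E^q,\qquad E^q=R^qh_*\Omega^{n-q}_{Y/U}\big|_V. \]
We give $E$ the metric defined by the $L^2$ norm of harmonic representatives
with respect to $\lambda|_{Y_b}$.
By the Lefschetz decomposition, this is the Hodge metric of a polarization of
the variation of Hodge structure $R^nh_*\R$ on $V$.
The summands $E^q$ are orthogonal.
Let $\theta\colon E^q\to E^{q+1}$ denote the Higgs field contracted with
$\partial/\partial x$.

Regard $X$ and $Y$ as schemes over $\A^1$ by means of $y$.
There are exact sequences
\begin{equation}
\label{eqn:sequence}
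0\longrightarrow \Omega^{p-1}_{X/U}\xrightarrow{\ dx\wedge\ }
\Omega^p_{X/\A^1}\longrightarrow \Omega^p_{X/U}\longrightarrow 0.
\end{equation}
The connecting homomorphisms of the corresponding sequences on $h^{-1}(V)$ are
the maps $\theta$, up to signs that will play no role \cite[\S 1.4]{katz}.
Tensoring \eqref{eqn:sequence} with $\omega^{-1}$, we obtain connecting
homomorphisms
\[ \tau\colon F^q\to F^{q+1},\qquad
F^q=R^qf_*(\Omega^{n-q}_{X/U}\otimes\omega^{-1}). \]
Since $f$ is smooth, these are defined over all of $U$.

Pullback of forms, followed by multiplication by $\eta$, maps the sequences
\eqref{eqn:sequence} tensored with $\omega^{-1}$ to the sequences on $h^{-1}(V)$.
So it induces homomorphisms $\rho\colon F^q|_V\to E^q$ with
$\theta\circ\rho=\pm\rho\circ\tau$.
We have $F^0=\cO_U$, and we define holomorphic sections of $E$ by
\[ e_q=\theta^q\rho(1)=\pm\rho(\tau^q(1)),\qquad e=e_0+e_1+\dots+e_n. \]
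The value $e_0(b)$ is a holomorphic $n$-form on $Y_b$ whose $m$th power is the
pullback of the pluricanonical form $s|_{X_b}$.
As $Y_b\to X_b$ is surjective, there is a constant $c_n>0$ with
\begin{equation}
\label{eqn:compare}
\nu_s\le c_n\|e_0\|^2\le c_n\|e\|^2\qquad\text{on $V$.}
\end{equation}

\subsection{Two estimates}

\begin{lemma}
\label{lem:local}
Every point of $U$ has an analytic neighborhood $N$ such that $\|e\|$ is bounded
on $N\cap V$.
\end{lemma}

\begin{proof}
Fix $q$. Let $N'\subset U$ be a Stein neighborhood of the point, and let $N$ be a
neighborhood that is relatively compact in $N'$.
Over $N'$, the section $\tau^q(1)$ comes from a class in
$H^q(f^{-1}(N'),\Omega^{n-q}_{X/U}\otimes\omega^{-1})$.
Choose a Dolbeault representative. Using a $C^\infty$ splitting of the surjection
of vector bundles $\Omega^{n-q}_X\to\Omega^{n-q}_{X/U}$, lift it to a
$C^\infty$ form of type $(n-q,q)$ on $f^{-1}(N')$ with values in $\omega^{-1}$.
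Pulling back by $\psi$ and multiplying by $\eta$, we get a $C^\infty$ form
$\beta$ on $h^{-1}(N')$.
For $b\in N'\cap V$, the restriction $\beta|_{Y_b}$ is $\bar\partial$-closed and
represents $\pm e_q(b)$.

Since $h$ is proper, the pointwise norm of $\beta$ with respect to $\lambda$ is
at most some constant $M$ on $h^{-1}(N)$.
Restriction to a submanifold does not increase pointwise norms, and the harmonic
form has the least $L^2$ norm in its Dolbeault class. Hence
\[ \|e_q(b)\|^2\le M^2\int_{Y_b}\lambda^n/n!\qquad (b\in N\cap V), \]
and the integral is independent of $b$.
\end{proof}

\begin{lemma}
\label{lem:subharmonic}
The function $u=\log\|e\|^2+|x|^2$ is subharmonic, or identically $-\infty$, on
each connected component of $V\cap\{y=c\}$, for every $c\in\C$.
\end{lemma}

\begin{proof}
Let $\theta^*$ be the adjoint of $\theta$.
By Griffiths's formula \cite[Thm.\ 5.2]{griffiths}, the curvature $\Theta$ of $E$
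satisfies
\[ \langle\Theta(\partial_x,\partial_{\bar x})e,e\rangle
=\|\theta e\|^2-\|\theta^*e\|^2. \]
Now $\theta e=e_1+\dots+e_n$, and the $e_q$ are orthogonal, so
$\|\theta e\|\le\|e\|$.
Since $e$ is holomorphic, we have, wherever $e\ne 0$,
\[ \partial_x\partial_{\bar x}\log\|e\|^2\ge
-\frac{\langle\Theta(\partial_x,\partial_{\bar x})e,e\rangle}{\|e\|^2}\ge -1. \]
At the zeros of $e$ the function $u$ tends to $-\infty$, and the sub-mean value
inequality there is automatic.
\end{proof}

\subsection{The maximum principle}

\begin{proof}[Proof of Proposition \ref{prop:bounded}]
For small $r>0$, the coordinates $(x,y)$ identify a compact neighborhood of $o$
with $P=\{|x|\le r,\ |y|\le r\}$.
The set $\{|x|=r,\ |y|\le r\}$ is a compact subset of $U$.
By Lemma \ref{lem:local} it has a neighborhood $N$ such that $u$ is bounded
above on $N\cap V$, say by $M$.

For $0<|c|\le r$, the disc $D_c=\{|x|\le r,\ y=c\}$ is also a compact subset of
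$U$. For all but finitely many such $c$, the set $D_c\cap T$ is finite.
In that case $u$ is bounded above on $D_c\smallsetminus T$ by
Lemma \ref{lem:local}. So by Lemma \ref{lem:subharmonic} it is identically
$-\infty$ or extends to a subharmonic function on the interior of $D_c$.
The maximum principle gives $u\le M$ on $D_c\smallsetminus T$.

By \eqref{eqn:compare}, we have $\nu_s\le c_n\exp(M)$ on a dense subset of
$P\smallsetminus\{o\}$. By continuity the same holds on all of
$P\smallsetminus\{o\}$.
\end{proof}

\section{Proof of Theorem \ref{thm:klt}}
\label{sec:klt}

We verify the hypothesis of Proposition \ref{prop:second}.
Keep the notation $B$, $o$, $U$, $f$ of Section \ref{sec:integrals}, and assume
that the fibers of $f$ are of general type.

\subsection{Stable reduction}
The proper stack $\Mst$ admits a finite surjective morphism from a scheme
\cite[Thm.\ 16.6]{lmb}.
Pull this cover back to $U$, normalize $B$ in a dominant component, and resolve
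singularities and indeterminacy.
We obtain a smooth surface $B'$, a proper, surjective, generically finite
morphism $\pi\colon B'\to B$, and a stable family $g\colon W\to B'$ which agrees
with the pullback of $X^{\can}$ over $\pi^{-1}(U)$.

Let $j\colon U\to B$ be the inclusion. For $m$ a multiple of the integer $m_0$ of
(S2), put
\[ \cE_m=j_*f_*\omega_{X/U}^m,\qquad \cE'_m=g_*\omega^{[m]}_{W/B'}. \]
The sheaf $\cE_m$ is reflexive on a smooth surface, hence locally free.
It is generated by its global sections, which are the elements of
$H^0(X,\omega_{X/U}^m)$.
By (S2) and (S3), the sheaves $\pi^*\cE_m$ and $\cE'_m$ are identified over
$\pi^{-1}(U)$.

For $m>0$ and a local section $\sigma$ of $\cE'_m$, define
\[ I_\sigma(c)=\int_{W_c^{\sm}}|\sigma|^{2/m}\in[0,\infty], \]
where $W_c^{\sm}$ is the smooth locus of the fiber.
The union of these loci is open in $W$, and $g$ is a submersion on it.
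So $I_\sigma$ is lower semicontinuous in the analytic topology.
Since $W_c$ is reduced, $I_\sigma(c)>0$ whenever $\sigma(c)\ne 0$.
Finally, the integrals are birational invariants, so for $s\in H^0(B,\cE_m)$ we
have
\begin{equation}
\label{eqn:birational}
I_{\pi^*s}=\nu_s\circ\pi\qquad\text{on $\pi^{-1}(U)$.}
\end{equation}

\subsection{Comparison of canonical algebras}

\begin{lemma}
\label{lem:algebras}
For every positive multiple $m$ of $m_0$, the identification over $\pi^{-1}(U)$
extends to an isomorphism $\pi^*\cE_m\cong\cE'_m$.
\end{lemma}

\begin{proof}
Let $s\in H^0(B,\cE_m)$ be nonzero, and let $C\subset\pi^{-1}(o)$ be an
irreducible curve.
Near a general point $c\in C$, write $\pi^*s=t^{a}\sigma$, where $t$ is a local
equation of $C$, $a$ is an integer, and $\sigma$ is a section of $\cE'_m$ with
$\sigma(c)\ne 0$.
By lower semicontinuity, $I_\sigma$ is bounded below by a positive constant
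near $c$.
By \eqref{eqn:birational} and Proposition \ref{prop:bounded}, the function
$|t|^{2a/m}I_\sigma$ is bounded above on the complement of $C$ near $c$.
Thus $a\ge 0$.

So $\pi^*s$ has no poles, and we obtain a homomorphism $\pi^*\cE_m\to\cE'_m$.
Its determinant vanishes along an effective divisor $D$ supported in
$\pi^{-1}(o)$.
For each component $C$ of $D$, the bundle $\pi^*\cE_m|_C$ is trivial, so
\[ D\cdot C=\deg(\cE'_m|_C)\ge 0 \]
by (S2), applied to the normalization of $C$. Therefore $D^2\ge 0$.
The intersection form on the curves in $\pi^{-1}(o)$ is negative definite
(apply \cite[Lem.\ 3.40]{km} to the Stein factorization of $\pi$).
We conclude that $D=0$.
\end{proof}

Let $\cR=\bigoplus_{k\ge 0}\cE_{km_0}$.
The isomorphisms of Lemma \ref{lem:algebras} respect multiplication, since they
do so over $\pi^{-1}(U)$.
Hence $W\cong\Proj_{B'}\pi^*\cR$, and for every $c\in\pi^{-1}(o)$ the fiber
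$W_c$ is isomorphic to
\[ X_o:=\Proj\big(\cR\otimes_{\cO_B}\C(o)\big). \]
The closure of the graph of the coarse moduli map is the image of $B'$ in
$B\times\Mco$. We have shown that it has a single point over $o$.
By Zariski's main theorem the coarse moduli map extends to $B$, and it sends $o$
to the class of the stable variety $X_o$.

\subsection{Singularities of the limit}
The following lemma completes the proof of Theorem \ref{thm:klt}.

\begin{lemma}
\label{lem:klt}
The stable variety $X_o$ is normal and klt.
\end{lemma}

\begin{proof}
Take $m=m_0$ and $c\in\pi^{-1}(o)$, and identify $X_o$ with $W_c$.
By (S2) and Lemma \ref{lem:algebras}, the sections $\pi^*s$ with
$s\in H^0(B,\cE_m)$ generate the line bundle $\omega^{[m]}_{X_o}$.
By lower semicontinuity, \eqref{eqn:birational}, and
Proposition \ref{prop:bounded}, each of them satisfies
$I_{\pi^*s}(c)<\infty$.

Let $X_o^\nu$ be the normalization of $X_o$, with conductor divisor $\Delta$.
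Let $F$ be a prime divisor on a resolution of $X_o^\nu$, with discrepancy $a$
with respect to $(X_o^\nu,\Delta)$.
Choose $s$ such that $\pi^*s$ generates $\omega^{[m]}_{X_o}$ at the image of the
generic point of $F$.
As a rational $m$-canonical form on the resolution, $\pi^*s$ has order $ma$ along
$F$. So if $z$ is a local equation of $F$, then $|z|^{2a}$ is integrable near a
general point of $F$. This means that $a>-1$.

A component of $\Delta$ would have discrepancy $-1$, so $\Delta=0$.
As $X_o$ satisfies Serre's condition $S_2$, it is normal.
All of its discrepancies are greater than $-1$, so it is klt.
\end{proof}

\section{Families of surface singularities}
\label{sec:surfaces}

Let $B$ be a smooth variety and $U\subset B$ a large open subset.
Recall that a normal surface has Du Val singularities if and only if it is klt
with invertible dualizing sheaf, and that these are isolated hypersurface
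singularities \cite[\S 4.2]{km}.

\subsection{The index}

\begin{lemma}
\label{lem:index}
Let $W\to B$ be a stable family of klt surfaces.
If the fibers over $U$ have Du Val singularities, then so do all the fibers.
\end{lemma}

\begin{proof}
Let $w\in W_b$, and let $r$ be the index of the canonical divisor of $W_b$ at
$w$. The sheaf $\omega^{[r]}_{W/B}$ is flat over $B$ and its restriction to $W_b$
is invertible at $w$, so it is invertible near $w$.
A trivialization defines, over a neighborhood of $w$, a cover
\[ \tilde W=\Spec\bigoplus_{i=0}^{r-1}\omega^{[i]}_{W/B} \]
with an action of $\mu_r$.
By the definition of a stable family, $\tilde W$ is flat over $B$, and its fiber
over $b$ is the index one cover of $(W_b,w)$.
This fiber has a single point $\tilde w$ over $w$, at which it has a Du Val
singularity \cite[Cor.\ 5.21]{km}.

Choose three $\mu_r$-eigenfunctions on $\tilde W$ whose restrictions generate the
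maximal ideal of the fiber at $\tilde w$.
They give an equivariant embedding of the analytic germ $(\tilde W,\tilde w)$ in
$(\C^3\times B,(0,b))$, where $\mu_r$ acts linearly on $\C^3$.
By flatness the image is defined by one equation $\Phi=0$.
The function $b'\mapsto\Phi(0,b')$ vanishes at $b$, so its zero set has
codimension at most $1$. It therefore contains points $b'\in U$ arbitrarily close
to $b$. Each of these gives a fixed point $(0,b')\in\tilde W$.
But $\omega_{W/B}$ is invertible over $U$, so there $\tilde W$ is a
$\mu_r$-torsor over its image in $W$. Hence $r=1$.
\end{proof}

\subsection{The discriminant}

\begin{lemma}
\label{lem:smooth}
Let $W\to B$ be a flat morphism of finite type whose fibers are surfaces with
Du Val singularities. If it is smooth over $U$, then it is smooth.
\end{lemma}

\begin{proof}
Near a singular point of a fiber, $W$ is analytically isomorphic over $B$ to a
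hypersurface $\{\Phi=0\}$ in $\C^3\times B$.
The non-smooth locus is defined by $\Phi$ and its three partial derivatives in
the directions of $\C^3$, so it has dimension at least $\dim B-1$.
On the other hand, it is quasi-finite over $B\smallsetminus U$, which has
dimension at most $\dim B-2$. This is a contradiction.
\end{proof}

\subsection{Crepant modifications}
Let $W\to B$ be a flat projective family of normal connected surfaces with
Du Val singularities.
Then $W$ is Gorenstein, and it has rational singularities by Elkik's theorem
\cite{elkik}. So $W$ has canonical singularities \cite[Cor.\ 5.24]{km}.
The same applies to the restriction of $W$ to any smooth subvariety of $B$.

\begin{lemma}
\label{lem:crepant}
Let $\phi\colon W^+\to W$ be a projective birational morphism from a normal
variety, with $K_{W^+}=\phi^*K_W$.
Then $W^+\to B$ is flat, and for every $b\in B$ the fiber $W^+_b$ is a surface
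with Du Val singularities, with $W_b^+\to W_b$ birational and crepant.
\end{lemma}

\begin{proof}
After shrinking $B$ around $b$, choose smooth subvarieties
\[ B=B_d\supset B_{d-1}\supset\dots\supset B_0=\{b\},\qquad \dim B_i=i. \]
Let $\phi_i\colon W_i^+\to W_i$ be the base change of $\phi$ to $B_i$.
We show by descending induction that $W_i^+$ is a normal variety and that
$\phi_i$ is birational and crepant.

Assume this for some $i>0$.
Then $W_i^+$ has canonical singularities and Cartier canonical divisor, so it is
Gorenstein.
The Cartier divisor $W_{i-1}\subset W_i$ has canonical singularities, so the pair
$(W_i,W_{i-1})$ is plt by inversion of adjunction \cite[Thm.\ 5.50]{km}. We have
\[ K_{W_i^+}+W^+_{i-1}=\phi_i^*(K_{W_i}+W_{i-1}). \]
A $\phi_i$-exceptional component of the Cartier divisor $W^+_{i-1}$ would have
discrepancy at most $-1$, so there is none.
Thus $W^+_{i-1}$ is the strict transform of $W_{i-1}$. It is reduced, being
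generically reduced and Cohen--Macaulay.
The pair $(W_i^+,W^+_{i-1})$ is plt, so $W^+_{i-1}$ is normal
\cite[Prop.\ 5.51]{km}. By adjunction, $\phi_{i-1}$ is crepant.

The case $i=0$ gives the assertion about fibers.
Since $W^+$ is Cohen--Macaulay, $B$ is smooth, and all fibers have dimension $2$,
the morphism $W^+\to B$ is flat.
\end{proof}

\section{Proof of Theorem \ref{main-theorem}}
\label{sec:proof}

By Proposition \ref{prop:first}, it remains to prove the following.

\begin{thm}
Let $B$ be a smooth affine complex variety and $U\subset B$ a large open subset.
Every smooth projective family $f\colon X\to U$ of minimal surfaces of general
type has an extension over $B$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:klt}, the relative canonical model of $f$ extends to a stable
family $W\to B$ with klt fibers.
By Lemma \ref{lem:index} all the fibers have Du Val singularities. In particular,
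$W$ has canonical singularities.
Since $\omega_{X/U}$ is relatively semiample, the natural map
$\kappa\colon X\to W_U$ is a projective, birational, crepant morphism.
We extend it over $W$.

By \cite[Cor.\ 1.4.3]{bchm} there is a projective, birational, crepant morphism
$\phi'\colon W'\to W$ with $W'$ terminal and $\Q$-factorial.
The exceptional divisors of $\kappa$, and those of $W'_U\to W_U$, are exactly the
exceptional divisors over $W_U$ of discrepancy $0$.
So $X$ and $W'_U$ are isomorphic in codimension $1$.
Let $H$ be an $f$-ample divisor on $X$, and let $H'$ be the closure in $W'$ of its
strict transform.

Locally over $W$, the divisor $H'$ is linearly equivalent to an effective divisor
$D$. For small rational $\delta>0$ the pair $(W',\delta D)$ is klt, and
$K_{W'}+\delta D$ is $\phi'$-big and $\Q$-linearly equivalent over $W$ to
$\delta H'$.
By \cite[Thm.\ 1.2]{bchm} this pair has a log canonical model over $W$.
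Hence
\[ W^+=\Proj_W\bigoplus_{k\ge 0}\phi'_*\cO_{W'}(kH') \]
is a normal variety, projective and birational over $W$, and the map
$W'\dashrightarrow W^+$ extracts no divisors.
It follows that $W^+\to W$ is crepant.
Over $U$ the algebra is $\bigoplus_k\kappa_*\cO_X(kH)$, and $H$ is
$\kappa$-ample, so $W^+_U\cong X$.

By Lemma \ref{lem:crepant}, the projective morphism $W^+\to B$ is flat and its
fibers have Du Val singularities.
It is smooth over $U$, so it is smooth by Lemma \ref{lem:smooth}.
Each fiber is a crepant resolution of a surface with ample canonical divisor,
hence a minimal surface of general type.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:discriminant}]
Suppose that the closed set over which $f$ is not smooth has an irreducible
component $Z$ of codimension at least $2$.
Removing the other components from $S$, we may assume that $f$ is smooth over
$U=S\smallsetminus Z$.
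The fibers over $U$ have nef canonical divisor with $K^2>0$.
By Theorem \ref{main-theorem}, the family $X_U\to U$ has an extension
$\bar X\to S$.

Let $H$ be an $f$-ample line bundle on $X$, and let $k$ be large and such that
$kK_X$ is Cartier.
Then $H\otimes\cO_X(kK_{X/S})$ is $f$-ample.
Since $X$ is normal and $f^{-1}(Z)$ has codimension at least $2$, the variety $X$
is isomorphic to the right-hand side of \eqref{eqn:proj}, formed from
$X_U\to U$ and $H|_{X_U}$.
By Lemma \ref{lem:unique} we get $X\cong\bar X$ over $S$.
So $f$ is smooth, which is a contradiction.
\end{proof}

\end{document}
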